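\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfn}{Definition}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\A{\mathcal{A}}
\newcommand\CC{\mathcal{C}}
\newcommand\D{\mathcal{D}}
\newcommand\E{\mathcal{E}}
\newcommand\I{\mathcal{I}}
\newcommand\J{\mathcal{J}}
\newcommand\K{\mathcal{K}}
\newcommand\N{\mathcal{N}}
\newcommand\U{\mathcal{U}}
\newcommand\X{\mathcal{X}}
\newcommand\bA{\mathbf{A}}
\newcommand\bB{\mathbf{B}}
\newcommand\bR{\mathbf{R}}
\newcommand\bg{\mathbf{g}}
\newcommand\La{\Lambda}
\newcommand\oo{\omega}
\newcommand\p{\partial}
\newcommand\ve{\varepsilon}
\newcommand\ev{\langle s,u\rangle}
\newcommand\op[1]{\mathop{\rm #1}\nolimits}

\begin{document}

\title[Smooth Cartan-K\"ahler theorem for finite Lie class]{Smooth Cartan-K\"ahler theorem for\\ overdetermined systems of finite Lie class}
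\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth compatible system of PDEs, whose general solution formally depends on finitely many functions of one variable, has smooth local solutions through an open dense set of jets of every order. The system can be nonlinear, the numbers of independent and dependent variables are arbitrary, and nothing is assumed about the type or the multiplicities of the characteristics. This extends the existence statement of Lie's theorem on class $\oo=1$ to all finite classes. By Lewy's example it does not extend to functions of two variables. The proof combines a formal normal form on the space of integral curves with Nash-Moser iteration.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\E\subset J^k\pi$ be a formally integrable system of PDEs over an $n$-dimensional base $B$. If $\E$ is analytic, the Cartan-K\"ahler theorem \cite{BCG} provides a local solution through each of its points. The general solution then depends on $s_d$ functions of $d$ variables, where $s_d$ is the last nonzero Cartan character. When $d\le1$, the number $\oo=s_1$ is called the Lie class of $\E$, and we say that $\E$ has \emph{finite class}.

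For smooth systems the count of functions is only formal. Class $\oo=0$ is covered by the Frobenius theorem. Class $\oo=1$ is covered by Lie's theorem \cite{L}, which reduces the system to ODEs. Kruglikov \cite{K1} interpreted this reduction via rank 2 distributions, and based on it a generalized Lie-B\"acklund theorem \cite{K2}. For $\oo>1$ there is in general no such reduction, and, as noted in \cite{K1}, formal integrability no longer guarantees solutions. Indeed, Grushin's equation \cite{Gru} has class $2$ and no solution near a certain point. Lewy's equation \cite{Lw} has $d=2$ and no solution anywhere.

The known existence theorems for $\oo>1$ restrict the characteristics. Kaki\'e \cite{Ka1} treated scalar involutive systems on the plane with real distinct characteristics, having in view the problem for general involutive systems. Later he studied elliptic systems on the plane \cite{Ka2}. Yang \cite{Y} proved a smooth Cartan-K\"ahler theorem for involutive hyperbolic systems. On the elliptic side there are Nirenberg's complex Frobenius theorem \cite{N} and the linear theory surveyed in \cite{S}. These results leave aside general parabolic systems, such as those of \cite[\S7]{K2}, and mixtures of different types. Our main result removes all restrictions of this kind.

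\begin{theorem}\label{T1}
Let $\E$ be a smooth formally integrable system of finite class, with any number of independent and dependent variables. There is an open dense subset $\E_{\rm reg}$ in the space $\E_\infty$ of formal solutions such that for every $\vartheta\in\E_{\rm reg}$ and every $l$ some smooth local solution of $\E$ has the same $l$-jet as $\vartheta$.

In particular, the $l$-jets of smooth solutions contain an open dense subset of the prolongation $\E_l$ for every $l\ge k$.
\end{theorem}

Together with Lewy's example this gives a complete answer in terms of the Cartan characters. For $n\ge3$, all smooth formally integrable systems with a given $d$ have local solutions if and only if $d\le1$. Grushin's example shows that an exceptional set is unavoidable as soon as $\oo\ge2$.

The Cauchy data for a system of finite class, prolonged to involution, are the non-characteristic integral curves of its Cartan distribution. Over a fixed curve in $B$ they are parametrized by $\oo$ functions of one variable and some constants. The Cauchy problem is usually ill-posed, but the count of functions survives in the following form.

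\begin{theorem}\label{T2}
Let $\E$ be as in Theorem \ref{T1}, prolonged to involution, and let $c$ be a smooth non-characteristic integral curve whose jet at $0$ is regular. Then on some interval around $0$ the curve $c$ is a $C^\infty$-limit of integral curves that have the same projection to $B$ and lie on smooth solutions of $\E$.
\end{theorem}

Regularity is defined in Section \ref{S3}. It holds on an open dense set of jets of integral curves, and $\E_{\rm reg}$ is the projection of this set.

For $n\ge3$ we have to solve several compatible evolution equations at once. There are two obstacles. Cutting off the coefficients destroys compatibility, and different Fourier modes can be propagated only in different directions. We overcome the first in Section \ref{S4}, by pulling the system back along a family of curves with common ends. This family is degenerate, so in Sections \ref{S2} and \ref{S3} we find a normal form of the linearization that is valid for all deformations of a curve simultaneously. We overcome the second in Section \ref{S5}, by integrating each group of modes from its own vertex of a cube. The theorems are proved in Section \ref{S6}. Applications and limitations are discussed in Sections \ref{S7} and \ref{S8}.

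The normal form adapts the formal reduction of Turrittin \cite{T} and Levelt \cite{Lv} for irregular singular ODEs. Series in fractional derivatives were used for linear PDEs on the plane by Grigoriev \cite{Gri}. The iteration with a quadratic error follows the scheme of Moser and Hamilton \cite{Ha}.

\section{Compatible systems of finite class}\label{S1}

Formal integrability means that the prolongations $\E_i\subset J^i\pi$, $i\ge k$, are smooth submanifolds and the projections $\E_{i+1}\to\E_i$ are affine bundles. Their fibers are modelled on the symbols $g_{i+1}$. The space $\E_\infty=\varprojlim\E_i$ has the projective limit topology, and a smooth function on it depends on a jet of finite order. The system has class $\oo$ if $\dim g_i=\oo$ for all large $i$. Thus finite class means that the complex characteristic variety is finite. We assume $n\ge2$ and $\oo\ge1$, since the other cases reduce to ODEs. All considerations are local.

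The dual symbols form a finitely generated graded module over the symmetric algebra of $TB$, with Hilbert polynomial $\oo$. Hence at a given point the contraction $\iota_e:g_{i+1}\to g_i$ with a generic real vector $e$ is bijective for large $i$. We call such vectors non-characteristic.

After increasing $k$ we can assume that $\E=\E_k$ is an affine bundle over $\E_{k-1}$, that $\dim g_i=\oo$ for $i\ge k$, and that $\iota_e:g_{k+1}\to g_k$ is bijective near our point. This is what we mean by a system prolonged to involution. Contractions commute, so $\iota_e$ is then injective, and therefore bijective, on all higher symbols.

Put $\nu=n-1$ and choose coordinates $(x,t)=(x,t^1,\dots,t^\nu)$ on $B$ with $\p_x=e$. Extend them to coordinates $(x,t,w)$ on $\E_{k-1}$ and $(x,t,w,u)$ on $\E_k$, where $u\in\R^\oo$. Let $\D_x,\D_1,\dots,\D_\nu$ be the total derivatives, which are commuting vector fields on $\E_\infty$. By the above, $x,t,w,u,\D_xu,\D_x^2u,\dots$ are coordinates on $\E_\infty$, and
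\begin{equation}\label{sys}
\D_xw=G,\qquad \D_aw=H_a,\qquad \D_au=N_a\,\D_xu+K_a,
\end{equation}
where $G,H_a,N_a,K_a$ are smooth functions of $(x,t,w,u)$. The Cartan distribution $\CC_\E$ is the kernel of $dw-G\,dx-H\cdot dt$; a dot denotes summation over $a$. So the solutions of \eqref{sys}, read as a first order system for $w,u$, are the $k$-jets of solutions of $\E$.

\section{Deformations of integral curves}\label{S2}

Let $\J$ be the space of pairs consisting of a point of $\E_\infty$ and the infinite jet $(T_0=t,T_1,T_2,\dots)$ of a curve $t=T(x)$ through its base point, subject to $\det(1+T_1\cdot N)\ne0$. The projection $\J\to\E_\infty$ is open and surjective. For a smooth function $Y=Y(x)$ with values in $\R^\nu$ put
$$
\p=\D_x+T_1\cdot\D+\sum_{i\ge1}T_{i+1}\cdot\p_{T_i},\qquad
\delta_Y=Y\cdot\D+\sum_{i\ge1}Y^{(i)}\cdot\p_{T_i}.
$$
Since the total derivatives commute,
$$
[\p,\delta_Y]=0,\qquad[\delta_Y,\delta_Z]=0,\qquad\delta_Yx=0.
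$$
The function $u_i=\p^iu$ equals $(1+T_1\cdot N)^i\D_x^iu$ modulo lower order terms. Thus $(x,w,T_i,u_i)$ are coordinates on $\J$, and in these coordinates
$$
\p w=\Gamma(x,T_0,T_1,w,u),\qquad \D_au=\Theta_a(x,T_0,T_1,w,u,u_1),
$$
where $\Gamma=G+T_1\cdot H$. In other words, $\J$ is the space of infinite jets of non-characteristic integral curves, and $\delta_Y$ moves such a curve inside a formal solution.

Let $\A$ be the algebra of complex smooth functions on an open set $\U\subset\J$. We take $\U$ to be defined by finitely many coordinates. Put $\La=\p+1$, and denote by $\Psi_q$ the ring of formal series $\sum_{r\le r_0}a_r\La^r$, where $r\in\frac1q\Z$ and $a_r\in\A$, with the product given by
\begin{equation}\label{leib}
\La^ra=\sum_{j\ge0}\binom rj(\p^ja)\La^{r-j}.
\end{equation}
The order $\op{ord}P$ is the largest exponent present in $P$. We have $\op{ord}[P,P']\le\op{ord}P+\op{ord}P'-1$. The fields $\delta_Y$ act on the coefficients and are derivations of $\Psi_q$.

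By a \emph{form} we mean a linear map $Y\mapsto A[Y]$ to square matrices over $\Psi_q$, of bounded order, each coefficient of which is a finite $\A$-linear combination of the components of $Y,Y',Y'',\dots$ A form is \emph{flat} if
\begin{equation}\label{flat}
\delta_YA[Z]-\delta_ZA[Y]=[A[Y],A[Z]].
\end{equation}
An invertible matrix $g$ over $\Psi_q$ acts by the gauge transformation
$$
A^g[Y]=gA[Y]g^{-1}+(\delta_Yg)g^{-1},
$$
which preserves flatness. The linearization of $\E$ defines the $\oo\times\oo$ form
\begin{equation}\label{lin}
A[Y]=\sum_aY^a\bigl(\Theta_{a,u_1}\p+\Theta_{a,u}+\Theta_{a,w}(\p-\Gamma_w)^{-1}\Gamma_u\bigr)
\end{equation}
of order at most $1$. Here the subscripts $u_1,u,w$ denote Jacobi matrices.

\begin{lem}\label{L1}
The form \eqref{lin} is flat.
\end{lem}

\begin{proof}
Let $\mathcal M$ be the module of 1-forms on $\U$ modulo $dx$ and all $dT_i$. The fields $\p$ and $\delta_Y$ act on it by commuting Lie derivatives. Over $\A[\p]$ it has the generators $du,dw$ and the defining relation $(\p-\Gamma_w)dw=\Gamma_u\,du$. So $\Psi_1\otimes_{\A[\p]}\mathcal M$ is free with basis $du$, and in it $\delta_Ydu=A[Y]du$. Now \eqref{flat} is the identity $[\delta_Y,\delta_Z]du=0$.
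\end{proof}

\section{Regular jets}\label{S3}

We call the following matrices \emph{elementary}:
\begin{itemize}
\item[(a)] $\La^{\mathbf k}=\op{diag}(\La^{k_1},\La^{k_2},\dots)$ with $k_i\in\Q$;
\item[(b)] invertible matrices $g_0$ over $\A$;
\item[(c)] $1+h\La^{-r}$, where $r>0$ is rational and $h$ is a matrix over $\A$ whose nonzero entries lie in $I_1\times I_2$ for disjoint index sets $I_1,I_2$.
\end{itemize}
The inverse of a matrix of type (c) is $1-h\La^{-r}$.

\begin{dfn}
A point $\zeta\in\J$ is \emph{regular} if on a neighborhood $\U$ of $\zeta$ the following two conditions hold.

$(N)$ For some finite product $g$ of elementary matrices
$$
A^g[Y]=\bigoplus_j\Bigl(\sum_{0<r\le1}(Y\cdot\beta_{j,r})\La^r\,\op{Id}+C_j[Y]\Bigr)+R[Y],
$$
where $\beta_{j,r}\in\A^\nu$, $\op{ord}C_j\le0$ and $\op{ord}R\le-1$.

$(S)$ For each pair $\alpha=(j,\pm)$ put $\gamma_{\alpha,r}=\op{Re}(e^{\pm i\pi r/2}\beta_{j,r})$. Either all $\gamma_{\alpha,r}$ vanish on $\U$, or the one with the largest $r$ among those not identically zero is nonzero at $\zeta$. In the second case we denote it by $\gamma_\alpha$.
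\end{dfn}

It is essential that no derivatives of $Y$ occur in the terms of positive order. For $\oo=1$ every point is regular, with $g=1$ and $\gamma_{\alpha,1}=0$.

\begin{prop}\label{P1}
Regular points form an open dense subset of $\J$.
\end{prop}

The proof is algebraic and is given in the Appendix. We define $\E_{\rm reg}$ as the union, over all charts \eqref{sys}, of the projections of the sets of regular points. It is open and dense in $\E_\infty$.

\section{Localization}\label{S4}

Fix a regular point $\zeta$, lying over $x=0$. After a linear change of $t$ no component of any $\gamma_\alpha(\zeta)$ is zero. We shrink $\U$ so that these components stay bounded away from zero, and so that each factor of $g$ of type (b) takes values in a ball contained in $GL_\oo(\C)$.

Let $(T^\circ,w^\circ,u^\circ)$ be a smooth integral curve with jet $\zeta$ at $0$. One exists by Borel's theorem, applied to $T^\circ$ and $u^\circ$. Choose a small $\ve$ such that its jets over $I=[-3\ve,3\ve]$ lie in $\U$. We regard $I$ as an arc of $S^1=\R/2\pi\Z$ and extend $u^\circ$ smoothly to $S^1$. Fix smooth functions $\chi\ge0$ and $0\le\psi\le1$ on $S^1$ such that $\chi$ is positive exactly on $(-\ve,\ve)$, while $\psi$ is supported inside $I$ and equals $1$ on $[-2\ve,2\ve]$.

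For $(s,u)\in\R^\nu\times C^\infty(S^1,\R^\oo)$ close to $(0,u^\circ)$ put
$$
T=T^\circ+\chi s,
$$
and let $W=W(s,u)$ be the solution on $I$ of
$$
W'=\Gamma(x,T,T',W,u),\qquad W(-3\ve)=w^\circ(-3\ve).
$$
For $f\in\A$ denote by $f\ev$ the function on $I$ obtained by evaluating $f$ on the jets of the integral curve $(T,W,u)$. This evaluation takes $\p$ to $d/dx$. Let $Y_a=\chi e_a$, where $e_a$ is the standard basis of $\R^\nu$, and put
$$
\delta_a=\delta_{Y_a},\qquad F_a(s,u)=(\delta_au)\ev=\chi\,\Theta_a\ev.
$$
We extend $F_a$ by zero to $S^1$. For a function $P(s,u)$ let $P'\varphi$ be its derivative in $u$ in the direction $\varphi$, and define the vector fields $\X_a$ by
$$
\X_aP=\frac{\p P}{\p s^a}+P'F_a.
$$
From now on $\p_a$ stands for differentiation in $s^a$.

\begin{lem}\label{L2}
We have $\X_a(f\ev)=(\delta_af)\ev$ and $\X_aF_b=\X_bF_a$. Every smooth solution of
\begin{equation}\label{evol}
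\p_au=F_a(s,u),\qquad s\in Q=[-\kappa,\kappa]^\nu,
\end{equation}
gives a solution $(W,u)$ of \eqref{sys} on the open set of points $(x,T^\circ(x)+\chi(x)s)$ with $|x|<\ve$ and $s$ interior to $Q$.
\end{lem}

\begin{proof}
The first formula holds for $f=x,T_i,u_i$ by construction. The difference $y=\X_aW-\chi H_a\ev$ satisfies
$$
y'=\X_a(\Gamma\ev)-(\delta_a\Gamma)\ev=\Gamma_wy,\qquad y(-3\ve)=0.
$$
Hence $y=0$, and the formula holds for all $f$ by the chain rule. Consequently $\X_aF_b=(\delta_a\delta_bu)\ev$ is symmetric in $a,b$.

On the indicated open set we can use $(x,t)$ as coordinates, and then $\p_a=\chi\,\p_{t^a}$. For $f=w$ and $f=u$ the $t^a$-derivative of $f\ev$ along a solution of \eqref{evol} is therefore $(\D_af)\ev$. The $x$-derivative at fixed $t$ is $(\p f-T_1\cdot\D f)\ev=(\D_xf)\ev$. This gives \eqref{sys}.
\end{proof}

Thus we have replaced $\E$ by commuting evolution equations on a circle. Next we transfer the normal form to their linearizations.

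On the circle $\La^r$ denotes the Fourier multiplier $(1+i\xi)^r$, with the principal branch, and $\|v\|_m=\|\La^mv\|_{L^2}$. All estimates are claimed for $(s,u)$ in a neighborhood
$$
\N=\{|s|+\|u-u^\circ\|_D<\eta\},
$$
and we write $\mu_m=1+\|u\|_{m+d}$. The integers $d\le D$ will be increased, and $\eta$ decreased, finitely many times. They never depend on the running index $m$.

Nonlinear differential operators and solution operators of ODEs are smooth tame maps, and this class is closed under composition \cite[Part II]{Ha}. Hence $\|\psi f\ev\|_m\le C_m\mu_m$ for $f\in\A$. Moreover, each family of linear operators $P(s,u)$ constructed below is smooth tame, so that
\begin{equation}\label{bil}
\|(P'\varphi)v\|_m\le C_m\bigl(\|\varphi\|_{m+d}\|v\|_d+\|\varphi\|_d\|v\|_{m+d}+\mu_m\|\varphi\|_d\|v\|_d\bigr).
\end{equation}

We say that a family $P(s,u)$ \emph{has order $r$} if for every large enough $\ell$ there are $d$ and $\N$ such that
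\begin{equation}\label{ord}
\|Pv\|_m\le C_m\bigl(\|v\|_{m+r}+\mu_m\|v\|_{\ell+r}\bigr),\qquad m\ge\ell.
\end{equation}
Orders add under composition. Let $\Pi_+$ and $\Pi_-$ be the projections to the frequencies $\xi\ge0$ and $\xi<0$.

\begin{lem}\label{L3}
Suppose that $a=a(s,u)$ satisfies $\|a\|_m\le C_m\mu_m$ for all $m$. Then for every $L\ge0$ the operator $\La^ra-\sum_{j<L}\binom rja^{(j)}\La^{r-j}$ has order $r-L$, and $[\Pi_\pm,a]$ has order $-L$.
\end{lem}

\begin{proof}
Put $\langle\xi\rangle=|1+i\xi|$. By Taylor's formula and Peetre's inequality, the $(\xi,\xi')$ Fourier matrix entry of the first operator is at most
$$
C\,|\hat a(\xi-\xi')|\,\langle\xi-\xi'\rangle^{c}\,\langle\xi'\rangle^{r-L},\qquad c=c(r,L).
$$
The same bound with $r=0$ holds for the second operator, because its entries vanish unless $|\xi'|\le|\xi-\xi'|$. Now use $\langle\xi\rangle^m\le C_m(\langle\xi'\rangle^m+\langle\xi-\xi'\rangle^m)$ and Young's inequality.
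\end{proof}

We say that $P$ \emph{has expansion} $\sum a_r\La^r$, with coefficients as in Lemma \ref{L3}, if $P-\sum_{r>-L}a_r\La^r$ has order $-L$ for every $L$. By the lemma, expansions are multiplied according to \eqref{leib}.

The linearization $\bA_a=F_a'(s,u)$ has expansion $A[Y_a]\ev$. Only the nonlocal term needs a comment. Let $\Xi$ be a fundamental matrix of $d/dx-\Gamma_w$ on $I$. The variation of $W$ in the direction $v$ equals $\Xi\int_{-3\ve}^x\Xi^{-1}\Gamma_uv$. On the support of $\chi$ this is
$$
\Xi\,\bigl(\p^{-1}(\psi\,\Xi^{-1}\Gamma_uv)+c_1+c_2x\bigr),
$$
where $\p^{-1}$ is the multiplier $(i\xi)^{-1}$ on nonzero frequencies and $|c_1|+|c_2|\le C\|v\|_0$. The terms with $c_1,c_2$ contribute an operator of every negative order. The first term contributes the expansion $\Xi\,\p^{-1}\Xi^{-1}\Gamma_u=(\p-\Gamma_w)^{-1}\Gamma_u$, as required.

Define an operator $\bg(s,u)$ on $C^\infty(S^1,\C^\oo)$ by replacing the factors of $g$ of types (a), (b), (c) respectively with
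$$
\La^{\mathbf k},\qquad\psi\,g_0\ev+(1-\psi)g_0(\zeta),\qquad1+\psi\,h\ev\La^{-r}.
$$
Each of these has an explicit inverse, so $\bg$ is exactly invertible. Put
$$
\bB_a=\bg\bA_a\bg^{-1}+(\X_a\bg)\bg^{-1}.
$$
Differentiating $\X_aF_b=\X_bF_a$ in $u$ we get $\X_a\bA_b-\X_b\bA_a=[\bA_a,\bA_b]$. Since $[\X_a,\X_b]=0$, it follows that
\begin{equation}\label{Bflat}
\X_a\bB_b-\X_b\bB_a=[\bB_a,\bB_b].
\end{equation}

By Lemma \ref{L2} the expansions of $\bA_a$ and $\X_a\bg$ vanish outside $[-\ve,\ve]$, and $\psi=1$ near this interval. Hence $\bB_a$ has expansion $A^g[Y_a]\ev$, extended by zero. For $\alpha=(j,\pm)$ let $\Pi_\alpha$ be the product of $\Pi_\pm$ and the projection to the $j$-th block. Condition $(N)$ and Lemma \ref{L3} give
\begin{equation}\label{split}
\begin{gathered}
\bB_a=\sum_\alpha\bB_{a,\alpha}+\bR_a,\\
\bB_{a,\alpha}=\Pi_\alpha\Bigl(\chi\sum_{0<r\le1}\beta^a_{j,r}\ev\La^r+\mathbf C_{a,j}\Bigr)\Pi_\alpha,
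\end{gathered}
\end{equation}
where $\mathbf C_{a,j}$ has order $0$ and $\bR_a$ has order $-1$. We fix an integer $\ell\ge1$ for which \eqref{ord} holds for these operators. We take $D\ge\ell+d$, so that $\mu_\ell$ is bounded on $\N$.

\section{The linearized problem}\label{S5}

For functions on $Q\times S^1$ put $|v|_m=\max_{s\in Q}\|v(s)\|_m$. A smooth real function $u$ is \emph{admissible} if $(s,u(s))\in\N$ for all $s\in Q$. In this section $\mu_m=1+|u|_{m+d}$, and all operators are evaluated at $(s,u(s))$. The error of $u$ is
$$
\Phi_a=\Phi_a(u)=\p_au-F_a(s,u).
$$

\begin{prop}\label{P2}
There are $\kappa_0$, $d$ and $\N$ with the following property. For $\kappa\le\kappa_0$ and every admissible $u$ with $|\Phi|_d\le1$ there is a smooth real $v$ such that $v$ and $z_a=\p_av-\bA_av+\Phi_a$ satisfy
$$
|v|_m+|z|_m\le C_m\bigl(|\Phi|_{m+d}+\mu_m|\Phi|_d\bigr)\quad(m\ge0),\qquad|z|_0\le C|\Phi|_d^2.
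$$
The constants do not depend on $\kappa$ and $u$.
\end{prop}

\begin{proof}
\emph{Step 1: the energy estimate.} Let $p_\alpha$ be the vertex of $Q$ with coordinates $\kappa\op{sign}\gamma_\alpha^a$. If all $\gamma_{\alpha,r}$ vanish, take any vertex. For $s\in Q$ put $h=s-p_\alpha$. In the first case $h\cdot\gamma_\alpha\le-c|h|$ on $\U$, with $c>0$. For $\pm\xi\ge0$ and $0<r\le1$ we have $(1+i\xi)^r=e^{\pm i\pi r/2}|\xi|^r+O(1)$. So in both cases $(S)$ and $\chi\ge0$ give
$$
\op{Re}\Bigl(\chi\sum_r(h\cdot\beta_{j,r})(1+i\xi)^r\Bigr)\le C|h|\qquad\text{for }\pm\xi\ge0.
$$

The sharp G\aa rding inequality \cite[Theorem 18.1.14]{Ho} says that an operator whose first order symbol has nonpositive real part is bounded above in $L^2$, with a bound depending on finitely many seminorms of the symbol. We apply it to the above symbol, cut off smoothly outside the half-line. To pass to $H^m$ we use \eqref{ord} for $\mathbf C_{a,j}$, and for $r\le1\le m$ the standard commutator estimate
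$$
\|[\La^m,a]\La^ry\|_0\le C_m\bigl(\|a\|_2\|y\|_m+\|a\|_{m+1}\|y\|_1\bigr).
$$
As a result, for $y=\Pi_\alpha y$, for $m\ge\ell$, and at every point of $\N$,
\begin{equation}\label{energy}
\op{Re}\Bigl(\sum_ah^a\bB_{a,\alpha}y,\,y\Bigr)_m\le C_m|h|\bigl(\|y\|_m+\mu_m\|y\|_\ell\bigr)\|y\|_m.
\end{equation}

\emph{Step 2: integration from the vertices.} Given smooth $f=(f_1,\dots,f_\nu)$ and an integer $i\ge0$, consider on $0\le\sigma\le1$ the Cauchy problem
$$
\frac{dy}{d\sigma}=\sum_ah^a\bigl(\bB_{a,\alpha}y+\sigma^i\Pi_\alpha f_a\bigr),\qquad y(0)=0,
$$
where $\bB_{a,\alpha}$ and $f_a$ are evaluated at $p_\alpha+\sigma h$. By \eqref{energy} and Galerkin approximation it has a unique smooth solution, which depends smoothly on $s$. Define $\I_if$ by $\Pi_\alpha(\I_if)(s)=y(1)$. As $|h|\le C\kappa$, Gronwall's inequality gives, uniformly in $i$,
\begin{equation}\label{I}
|\I_if|_\ell\le C\kappa|f|_\ell,\qquad|\I_if|_m\le C_m\bigl(|f|_m+\mu_m|f|_\ell\bigr).
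\end{equation}
Rescaling $\sigma$ shows that $V=\I_0f$ satisfies
$$
\sum_a(s-p_\alpha)^a\,\Pi_\alpha(\p_aV-\bB_{a,\alpha}V-f_a)=0.
$$

Put $\K_iV=\I_i(\bR_1V,\dots,\bR_\nu V)$. Recall that $\bR_a$ has order $-1$. Using \eqref{I} and interpolation of $|V|_{m-1}$ between $|V|_m$ and $|V|_\ell$, we get for small $\kappa_0$ and all integers $m\ge\ell$
\begin{equation}\label{contr}
|\K_iV|_\ell\le\tfrac14|V|_\ell,\qquad|\K_iV|_m\le\tfrac14|V|_m+C_m\mu_m|V|_\ell.
\end{equation}
Here $\kappa_0$ does not depend on $m$. Iterating,
$$
|\K_i^jV|_m\le4^{-j}\bigl(|V|_m+4jC_m\mu_m|V|_\ell\bigr).
$$
Take $f_a=\bg\Phi_a$ and $V=-\sum_{j\ge0}\K_0^j\I_0f$. The series converges in every norm $|\cdot|_m$, and after increasing $d$ we have
\begin{equation}\label{V}
|V|_m\le C_m\bigl(|\Phi|_{m+d}+\mu_m|\Phi|_d\bigr).
\end{equation}

The function $V$ is smooth in $s$. Indeed, differentiate the Cauchy problem in $s$. For a multi-index $\tau$ we find that $\p_s^\tau\K_0V-\K_{|\tau|}\p_s^\tau V$ is a linear expression in the $s$-derivatives of $V$ of order less than $|\tau|$, continuous with a finite loss of $x$-derivatives. By \eqref{contr} and induction on $|\tau|$, the terms of the series differentiated $\tau$ times are $O(j^{c}4^{-j})$ in every norm $|\cdot|_m$, with $c$ depending on $\tau$ and $m$.

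Let $\nabla_a=\p_a-\bB_a$ and $Z_a=\nabla_aV+\bg\Phi_a$. Since $V=\K_0V-\I_0f$,
\begin{equation}\label{rad}
\sum_a(s-p_\alpha)^a\,\Pi_\alpha Z_a=0\qquad\text{on }Q,\text{ for every }\alpha.
\end{equation}

\emph{Step 3: the remaining components.} Along $u$ we have $\p_a[P(s,u(s))]=\X_aP+P'\Phi_a$. This yields
\begin{equation}\label{intw}
\nabla_a(\bg\varphi)=\bg(\p_a-\bA_a)\varphi+(\bg'\Phi_a)\varphi.
\end{equation}
It also turns $\X_aF_b=\X_bF_a$ into the identity $(\p_a-\bA_a)\Phi_b=(\p_b-\bA_b)\Phi_a$. Combining these with \eqref{Bflat}, we compute
\begin{align*}
\Omega_{ab}&:=\nabla_aZ_b-\nabla_bZ_a\\
&\phantom{:}=(\bB_a'\Phi_b-\bB_b'\Phi_a)V+(\bg'\Phi_a)\Phi_b-(\bg'\Phi_b)\Phi_a.
\end{align*}
By \eqref{bil} and \eqref{V}, after increasing $d$ and $D$, the quantity $|\Omega|_m$ obeys the bound \eqref{V}. For $m$ in any range fixed beforehand it is also at most $C|\Phi|_d^2$.

Apply $\Pi_\alpha$ to the definition of $\Omega_{ab}$, multiply by $(s-p_\alpha)^a$ and sum over $a$. By \eqref{rad} the terms $\bB_{b,\alpha}Z_a$ drop out, and
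$$
\sum_a(s-p_\alpha)^a\,\p_b\Pi_\alpha Z_a=-\Pi_\alpha Z_b.
$$
What remains says that $y(\sigma)=\sigma\,\Pi_\alpha Z_b(p_\alpha+\sigma h)$ solves the Cauchy problem of Step 2 with $i=1$. More precisely,
$$
Z_b=\I_1\bigl((\Omega_{ab}+\bR_aZ_b-\bR_bZ_a)_{a=1}^\nu\bigr).
$$
After decreasing $\kappa_0$, the terms with $\bR$ satisfy \eqref{contr} and can be absorbed. So $|Z|_m\le C_m(|\Omega|_m+\mu_m|\Omega|_\ell)$ for $m\ge\ell$.

Finally put $v=\op{Re}(\bg^{-1}V)$. Since $\bA_a$ and $\Phi_a$ are real, \eqref{intw} gives
$$
z_a=\op{Re}\,\bg^{-1}\bigl(Z_a-(\bg'\Phi_a)\bg^{-1}V\bigr).
$$
The claimed estimates follow, with a larger $d$.
\end{proof}

\section{Proof of the main results}\label{S6}

We solve \eqref{evol} by iteration. Let $S_\theta$, $\theta\ge1$, be the projection to the frequencies $|\xi|\le\theta$. For $u$ as in Proposition \ref{P2} put
$$
u^+=u+S_\theta v,\qquad e(u)=|\Phi(u)|_d,\qquad M_m(u)=1+|u|_m+|\p_su|_m.
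$$
There is a number $b$, independent of $m$, such that
\begin{align}
|u^+-u|_m&\le C_m\theta^me(u)&&(m\ge0),\label{n1}\\
M_m(u^+)&\le C_m\theta^bM_m(u)&&(m\ge b),\label{n2}\\
e(u^+)&\le C\theta^be(u)^2+C_m\theta^{b-m}M_m(u)&&(m\ge b),\label{n3}
\end{align}
where in \eqref{n3} we assume that $u^+$ is admissible.

Indeed, \eqref{n1} follows from $|v|_0\le Ce(u)$. Since $\p_av=\bA_av+z_a-\Phi_a$, Proposition \ref{P2} bounds the norms $|\cdot|_m$ of $v$, $\p_av$, $\bA_av$ and $\Phi_a$ by $C_mM_{m+b_0}(u)$ for a fixed $b_0$. This gives \eqref{n2}. Next,
$$
\Phi_a(u^+)=S_\theta z_a-q_a+(1-S_\theta)(\Phi_a-\bA_av)+\bA_a(1-S_\theta)v,
$$
where $q_a=F_a(s,u^+)-F_a(s,u)-\bA_aS_\theta v$. By Proposition \ref{P2} and Taylor's formula, the first two terms are $O(\theta^be(u)^2)$ in the norm $|\cdot|_d$. The last two are $O(\theta^{b-m}M_m(u))$. This proves \eqref{n3}.

Fix $l$ and a number $c>\max(2b,D+l)$. We start with
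$$
u^{[0]}=u^\circ+\sum_as^aF_a(0,u^\circ),
$$
for which $e(u^{[0]})\le C\kappa$ and $M_m(u^{[0]})\le C_m$. Define $u^{[j+1]}=(u^{[j]})^+$ with $\theta=\theta_j=\theta_0^{(3/2)^j}$, where $\theta_0\ge2$, and write $e_j=e(u^{[j]})$. As long as the iteration is defined, \eqref{n2} gives
$$
M_m(u^{[j]})\le C_m^{j+1}\theta_j^{2b}\le C_m'\theta_j^{2b+1},
$$
with $C_m'$ independent of $\theta_0$ and $\kappa$. Therefore
\begin{equation}\label{rec}
e_{j+1}\le C\theta_j^be_j^2+C_m\theta_j^{3b+1-m}.
\end{equation}
Choose $m>3b+1+\frac32c$, then a large $\theta_0$, and then $\kappa$ so small that $e_0\le\theta_0^{-c}$. By induction $e_j\le\theta_j^{-c}$ for all $j$. All iterates are admissible, because by \eqref{n1}
$$
\sum_j|u^{[j+1]}-u^{[j]}|_{D+l}\le C\sum_j\theta_j^{D+l-c},
$$
and the right-hand side tends to $0$ as $\theta_0\to\infty$.

If $e_j=O(\theta_j^{-c'})$ with $c'>2b$, then \eqref{rec} with a large $m$ improves $c'$ to $(4c'-2b)/3$. Repeating this, we see that $e_j$ decays faster than any power of $\theta_j^{-1}$. By \eqref{n1} the iterates converge in every norm $|\cdot|_m$. The limit $u$ solves \eqref{evol}, and differentiating this equation shows that $u$ is smooth. Moreover, $|u-u^\circ|_{l+1}$ is as small as we wish.

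By Lemma \ref{L2} we get a smooth solution of $\E$ containing the integral curve $(T^\circ,W(0,u(0)),u(0))$ over $(-\ve,\ve)$. This curve is arbitrarily $C^l$-close to $(T^\circ,w^\circ,u^\circ)$, and $\ve$ does not depend on $l$. Theorem \ref{T2} is proved.

To prescribe the jet exactly, we introduce a parameter $\lambda=(\lambda_*,\lambda_0,\dots,\lambda_l)$ in a small closed ball around $0$. We add $\lambda_*$ to the initial value of $W$, and we add $\psi\sum_i\lambda_ix^i/i!$ to $u^\circ$ in the definition of $u^{[0]}$. All estimates are uniform in $\lambda$. Each iterate depends continuously on $\lambda$, by the same argument that gave smoothness in $s$. Hence so does the limit.

Let $\phi_0(\lambda)$ be the value of $(w,u,u_1,\dots,u_l)$ at $x=0$, $s=0$ for the initial approximation, and let $\phi(\lambda)$ be the same value for the solution. The map $\phi_0$ is a local diffeomorphism at $0$. The continuous map $\phi$ tends to $\phi_0$ uniformly as $\theta_0\to\infty$. By Brouwer's theorem, for large $\theta_0$ we have $\phi(\lambda)=\phi_0(0)$ for some $\lambda$. Since the jet of $T^\circ$ is fixed, these values determine a point of $\E_{k+l}$, which is the projection of $\zeta$. This proves the first claim of Theorem \ref{T1}. The second follows because the projections $\E_\infty\to\E_l$ are open and surjective.\qed

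\section{Applications}\label{S7}

For linear systems the exceptional set lies in the base and does not depend on the right-hand side. We obtain the following Poincar\'e lemma, with no ellipticity assumption.

\begin{theorem}\label{T3}
Let $P$ be a linear differential operator with smooth coefficients on $B$, such that the equation $P\varphi=0$ is formally integrable of finite class. There is an open dense set $B_0\subset B$ with the following property. Let $x_0\in B_0$, and let $f$ be smooth and such that $P\varphi=f$ is formally solvable at all points near $x_0$. Then every finite jet of a formal solution at $x_0$ is the jet of a smooth local solution.
\end{theorem}

\begin{proof}
The prolongations of $P\varphi=f$ are affine bundles modelled on those of $P\varphi=0$, so this system is formally integrable of the same class. Take $w,u$ to be linear functions of the jets. Then the right-hand sides of \eqref{sys} are affine, with linear parts independent of $f$. So the form \eqref{lin} does not depend on $f$, and its coefficients depend only on $x$ and the $T_i$. The proof of Proposition \ref{P1} can be carried out over the algebra of functions of these variables. Let $B_0$ be the projection to $B$ of the resulting open dense sets. All formal solutions over $B_0$ belong to $\E_{\rm reg}$, and Theorem \ref{T1} applies.
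\end{proof}

As an example take the Lax pair of the Kadomtsev-Petviashvili equation,
$$
\varphi_y=\varphi_{zz}+p\,\varphi,\qquad\varphi_x=\varphi_{zzz}+\tfrac32p\,\varphi_z+p_1\varphi,
$$
with any smooth $p,p_1$ for which the two operators commute. It is equivalent to three second order equations with symbols $\xi_z^2$, $\xi_z\xi_y$, $\xi_y^2-\xi_z\xi_x$. So $\dim g_i=3$ for $i\ge1$, and there is one triple characteristic $dx$. The formal solutions at a point are given by arbitrary series in $z$, and the $j$-jet of a solution determines $3j+1$ of their coefficients. This shows that the system is formally integrable of class $3$, and Theorem \ref{T3} applies. On the other hand, for $p=p_1=0$ the solutions $\exp(\tau z+\tau^2y+\tau^3x)$ with imaginary $\tau^3$ show that the Cauchy problem with data on the $x$-axis is ill-posed in every direction of the $(y,z)$-plane.

Let us return to symmetries. Lie-B\"acklund theorems compare the external symmetries, which preserve $\E$, with the internal ones, which preserve $\CC_\E$. Both notions are formal. For finite class they can be recovered from the action on smooth solutions.

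\begin{theorem}\label{T4}
Let $\E,\E'$ be smooth formally integrable systems of finite class, prolonged to involution and closed in their jet spaces. A Lie transformation that takes the prolonged smooth solutions of $\E$ to those of $\E'$ maps $\E$ into $\E'$. A diffeomorphism $\E\to\E'$ with the same property maps $\CC_\E$ into $\CC_{\E'}$.
\end{theorem}

\begin{proof}
By Theorem \ref{T1} the prolonged solutions are dense in $\E$, which gives the first claim. The points of $\E_{k+1}$ are $n$-planes in $\CC_\E$, and the tangent planes of solutions are dense among them. By continuity a diffeomorphism as in the statement takes all these planes into $\CC_{\E'}$. They span $\CC_\E$, because $\iota_e:g_{k+1}\to g_k$ is onto.
\end{proof}

Theorem \ref{T1} also applies to the equivalence problem. Suppose that the jets of formal equivalences between two smooth geometric structures form a formally integrable system of finite class. Then the structures are smoothly equivalent near every point of an open dense set. The counterexample of Guillemin and Sternberg \cite{GS} to such a statement for general $G$-structures is built on Lewy's operator.

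\section{Limitations of the theorem}\label{S8}

\emph{The class must be finite.} Lewy \cite{Lw} found $f\in C^\infty(\R^3)$ for which
$$
-\varphi_{x_1}-i\varphi_{x_2}+2i(x_1+ix_2)\varphi_{x_3}=f
$$
has no smooth solution on any open set. As a real system it is formally integrable, and its general solution formally depends on functions of two variables. Consider it on $\R^n$, $n\ge3$, together with $\varphi_{x_i}=0$ for $i>d+1$. This gives a system without local solutions for each $2\le d\le n-1$, where $d$ is again the index of the last nonzero character. Adding a free unknown gives $d=n$.

\emph{The exceptional set cannot be removed.} Grushin \cite{Gru} found a smooth $f$ for which $\varphi_t+it\varphi_x=f$ has no solution near the origin. This is a formally integrable system of class $2$. Adding variables on which $\varphi$ does not depend, and decoupled equations of class $1$, we get examples for all $n\ge2$ and $\oo\ge2$. Thus Lie's case $\oo=1$ is the only positive class for which solutions always pass through every point.

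\emph{Finite jets and density cannot be improved.} For the Cauchy-Riemann equations only convergent formal solutions are Taylor series of solutions, and only analytic Cauchy data extend to a neighborhood of a line.

\appendix
\section{The formal normal form}

We prove Proposition \ref{P1}. Openness is clear. Condition $(S)$ is achieved by shrinking $\U$ once for each $\alpha$. So we have to obtain $(N)$ on some nonempty open subset of any given open set $\U$. Below we shrink $\U$ finitely many times without changing the notation.

\begin{lem}\label{LA}
Let $A$ be a flat form of order at most $1$. After shrinking $\U$ and enlarging $q$, there is $g$ such that
$$
A^g=\bigoplus_j(\lambda_j\op{Id}+C_j),
$$
where the $\lambda_j$ are scalar forms of order at most $1$ and $\op{ord}C_j\le0$. Here $g$ is a finite product of elementary matrices and of formally convergent infinite products of matrices of type {\rm(c)}.
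\end{lem}

\begin{proof}
We use induction on the size $m$ of the matrices. For a form $E$ over $\Psi_q$ let $\rho(E)$ be the maximum of the means
$$
\frac1l\bigl(\op{ord}E_{i_1i_2}+\op{ord}E_{i_2i_3}+\dots+\op{ord}E_{i_li_1}\bigr),\qquad1\le l\le m.
$$
It belongs to $\frac1{q\,m!}\Z\cup\{-\infty\}$. For every rational $\rho\ge\rho(E)$ there is $\mathbf k\in\Q^m$ with $\op{ord}(\La^{\mathbf k}E\La^{-\mathbf k})\le\rho$. Indeed, give the edge $i\to j$ the weight $\op{ord}E_{ij}-\rho$, and let $k_j$ be the largest weight of a path, possibly empty, that ends at $j$.

Write $A=\lambda\op{Id}+E$, where $\lambda$ is a scalar form of order at most $1$ and $\rho(E)\le1$. Initially $\lambda=0$. Conjugation by $\La^{\mathbf k}$, or by an invertible matrix over $\A$, changes $\lambda\op{Id}$ by terms of order at most $0$. So if $\rho(E)\le0$, a transformation $\La^{\mathbf k}$ finishes the proof.

Let now $\rho=\rho(E)>0$. Choose $\mathbf k$ as above, and let $b[Y]$ be the coefficient of $\La^\rho$ in $\La^{\mathbf k}E[Y]\La^{-\mathbf k}$. Write \eqref{flat} for $A^{\La^{\mathbf k}}$. The terms involving only $\lambda$ are scalar, and the terms linear in the remaining part have order at most $\rho$. So the coefficient of $\La^{2\rho}$ shows that $[b[Y],b[Z]]$ is scalar. Being traceless, it is zero. Thus $b[Y]$ is a combination of finitely many commuting matrices $b_\tau$ over $\A$, whose coefficients are the components of $Y,Y',\dots$ There are two cases.

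\emph{Case 1: some $b_\tau$ has two distinct eigenvalues at some point.} Choose a polynomial $Y_0$ with $b[Y_0]=b_\tau$ at this point. Apply $\La^{\mathbf k}$, enlarging $q$. Near the point apply a matrix of type (b) that splits $b[Y_0]$ into two diagonal blocks with disjoint spectra. Then $\op{ad}b[Y_0]$ is invertible on off-diagonal matrices.

Suppose the off-diagonal part of $A[Y_0]$ has order $\rho-r$ with $r>0$. Let $h=h_{12}+h_{21}$ be off-diagonal. The transformation $(1+h_{12}\La^{-r})(1+h_{21}\La^{-r})$ changes $A[Y_0]$ by $[h,b[Y_0]]\La^{\rho-r}$ modulo lower order, since the contributions of $\delta_{Y_0}$ and $\lambda$ have order at most $-r$. So we can remove the off-diagonal terms one by one, and make $A[Y_0]$ block diagonal.

For any $Y$, by \eqref{flat}, the off-diagonal part $X$ of $A[Y]$ then satisfies $\delta_{Y_0}X=[A[Y_0],X]$. Since $\rho>0$, the leading coefficient of $X$ commutes with $b[Y_0]$, whence $X=0$. So $A$ splits into two smaller flat forms of order at most $1$, and the induction applies.

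\emph{Case 2: each $b_\tau$ has a single eigenvalue everywhere.} Here we keep $q$ fixed. The entry $b_{ij}$ vanishes unless $\rho-k_i+k_j\in\frac1q\Z$. If $\op{tr}b\not\equiv0$, then $\rho\in\frac1q\Z$, and we move $\frac1m(\op{tr}b)\La^\rho$ from $E$ to $\lambda$. Thus we may assume that all $b_\tau$ are nilpotent.

Grade $\C^m$ by giving the $i$-th basis vector the degree $k_i\bmod\frac1q\Z$. The $b_\tau$ are homogeneous. Hence the common kernel $V_l$ of all products of $l$ of them is a graded subspace. We have $b_\tau V_l\subset V_{l-1}$ and $V_m=\C^m$. After shrinking $\U$, the $V_l$ have constant dimension in each degree. So there is a degree preserving $g_0$ of type (b) that makes all $b_\tau$ strictly triangular with respect to some ordering of the indices.

The matrix $\La^{-\mathbf k}g_0\La^{\mathbf k}$ has entries in $\Psi_q$. It transforms $A$ to $\lambda\op{Id}+\tilde E$, where $\La^{\mathbf k}\tilde E\La^{-\mathbf k}$ has order at most $\rho$ and a strictly triangular coefficient at $\La^\rho$. Every cycle passes through a zero entry of this coefficient, so $\rho(\tilde E)<\rho$. The values of $\rho$ lie in the discrete set $\frac1{q\,m!}\Z$. Therefore after finitely many steps we arrive at Case 1 or at $\rho\le0$.
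\end{proof}

\begin{lem}\label{LB}
For the form \eqref{lin}, the terms of positive order in $\lambda_j[Y]$ contain no derivatives of $Y$.
\end{lem}

\begin{proof}
Fix $x_0$ and $Y$ with $Y(x_0)=0$. We must show that the terms of positive order in $\lambda_j[Y]$ vanish on the hypersurface $x=x_0$.

For rational $c$ let $\mathcal V_c$ be the set of matrix series $\sum a_r\La^r$ such that $a_r$ is divisible by $(x-x_0)^{\lceil r-c\rceil}$ whenever $r>c$. It contains all series of order at most $c$. By \eqref{leib} we have $\mathcal V_c\mathcal V_{c'}\subset\mathcal V_{c+c'}$, and $\delta_Y\mathcal V_c\subset\mathcal V_c$ because $\delta_Yx=0$. Formula \eqref{lin} shows that $A[Y]\in\mathcal V_0$. Hence there is $c$ such that for all $l$
\begin{equation}\label{Vf}
(\delta_Y-A^g[Y])^l\op{Id}=g\,(\delta_Y-A[Y])^lg^{-1}\in\mathcal V_c.
\end{equation}

Suppose the claim fails. Let $r>0$ be the largest exponent whose coefficient $a$ in $\lambda_j[Y]$ does not vanish identically on $x=x_0$. Since $\op{ord}\lambda_j\le1$, the terms with larger exponents belong to $\mathcal V_0$. So the $j$-th block of $A^g[Y]$ equals $a\La^r\op{Id}$ modulo $\mathcal V_{r-1/q}$. The $j$-th block of \eqref{Vf} is then $(-a)^l\La^{lr}\op{Id}$ modulo $\mathcal V_{lr-1/q}$. For large $l$ this forces $a^l=0$ on $x=x_0$, a contradiction.
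\end{proof}

It remains to make $g$ a finite product. Truncating the infinite products far enough replaces $g$ by $(1+E)g$ with $\op{ord}E\le-2$. This changes $A^g$ by a form of order at most $-1$. Together with Lemmas \ref{LA} and \ref{LB} this gives $(N)$, and Proposition \ref{P1} is proved.\qed

\end{document}
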